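\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newtheorem{theoremIntro}{Theorem}
\newtheorem{corollaryIntro}[theoremIntro]{Corollary}
\newtheorem{propositionIntro}[theoremIntro]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\kk}{\mathfrak{k}}
\DeclareMathOperator{\vol}{vol}

\title{Large subvarieties of quotients of bounded symmetric domains}
\author{Claude}
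\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S=X/\Lambda$ be a compact quotient of an irreducible bounded symmetric domain of dimension $n$ and of higher rank. For Siegel spaces, and for lattices defined by Hermitian forms, we show that in any infinite covering of $S$, a compact subvariety through a very general point has codimension at least about $n/4$. Equivalently, Hodge generic subvarieties of smaller codimension have arithmetic monodromy. For all $X$ and $\Lambda$ we prove a Lefschetz theorem: the fundamental group of a Hodge generic subvariety surjects onto $\Lambda$, up to a codimension which is asymptotic in large rank to the optimal value $n/2$. We also show that a family of $g$-dimensional Abelian varieties with at least $2g-1$ moduli has arithmetic monodromy as soon as this monodromy is Zariski dense in $\Sp_{2g}$.
\end{abstract}

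This article is about the compact subvarieties of the manifolds $X/\Gamma$, where $X=G/K$ is an irreducible bounded symmetric domain of dimension $n$ and $\Gamma$ is a discrete and torsion-free subgroup of $G$. They are the first obstruction to the Stein property. For the ball, they are controlled by the critical exponent $\delta(\Gamma)$. Dey and Kapovich \cite{DK} showed that there is no compact curve if $\delta(\Gamma)<2$. Sarem \cite{Sarem} showed that if $\delta(\Gamma)=2$, a compact curve forces $\Gamma$ to act cocompactly on a complex geodesic. He also raised the problem of extending the study of Stein quotients to domains of higher rank \cite[\S1.5]{Sarem}.

In higher rank, quotients of infinite volume can contain compact totally geodesic subvarieties of very small codimension. For the Siegel space of genus $g$, this codimension can be $g-1$, while $n=g(g+1)/2$. One would like to know what happens once these examples are set aside.

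\begin{question*}
Suppose that $X/\Gamma$ has infinite volume. How large can an irreducible compact subvariety of $X/\Gamma$ be, if its lifts to $X$ lie in no proper totally geodesic submanifold?
\end{question*}

We study this question when $\Gamma$ lies in a lattice $\Lambda$. An irreducible algebraic subvariety of the Shimura variety $X/\Lambda$ is called \textit{generic} (or Hodge generic) if it lies in none of the countably many proper special subvarieties. These are all totally geodesic. Our first result concerns the following two cases.
\begin{itemize}
\item[(S)] $G=\Sp_{2g}(\R)$ with $g\ge5$, and $\Lambda$ is any torsion-free cocompact lattice. We set $a=\lfloor (g-1)/2\rfloor$ and $\kappa=a(a+1)/2$.
\item[(U)] $G=\SU(p,q)$ with $p\ge4$ and $q\ge5$, and $\Lambda$ is a torsion-free cocompact arithmetic lattice defined by a Hermitian form over a CM field. We set $a=\lfloor p/2\rfloor$, $b=\lfloor (q-1)/2\rfloor$ and $\kappa=ab$.
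\end{itemize}
In both cases $\kappa/n$ tends to $1/4$ when the rank tends to infinity.

\begin{theoremIntro}\label{thm-thin}
In cases (S) and (U), let $\Gamma$ be a subgroup of $\Lambda$. Suppose that $X/\Gamma$ contains an irreducible compact subvariety of codimension less than $\kappa$ whose image in $X/\Lambda$ is generic. Then $\Gamma$ has finite index in $\Lambda$.
\end{theoremIntro}

Griffiths and Schmid \cite{GS} asked whether the monodromy group of an algebraic family is always arithmetic. It is not \cite{DM,Nori86,BT}, but Theorem \ref{thm-thin} gives a positive answer for families with many moduli.

\begin{corollaryIntro}\label{cor-monodromy}
In cases (S) and (U), let $f:B\to X/\Lambda$ be a holomorphic map from a connected projective manifold. If $f_*\pi_1(B)$ is Zariski dense in $G$ and $f(B)$ has codimension less than $\kappa$, then $f_*\pi_1(B)$ has finite index in $\Lambda$.
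\end{corollaryIntro}

For the fundamental group of the subvariety itself, instead of that of a resolution, we obtain surjectivity, in a larger range and for every cocompact lattice. Let $m$ be the dimension of the maximal boundary components of $X$:
\[
\begin{array}{c|cccccc}
G&\SU(p,q)&\Sp_{2g}(\R)&\mathrm{SO}^*(2l)&\mathrm{SO}_0(2,l)&E_{6(-14)}&E_{7(-25)}\\ \hline
n&pq&\binom{g+1}{2}&\binom{l}{2}&l&16&27\\[2pt]
m&(p-1)(q-1)&\binom{g}{2}&\binom{l-2}{2}&1&5&10
\end{array}
\]

\begin{theoremIntro}\label{thm-lefschetz}
Let $X$ be an irreducible bounded symmetric domain of rank at least two, and $\Lambda$ a torsion-free cocompact lattice of $G$. Let $Y$ and $Y'$ be generic subvarieties of $X/\Lambda$, of codimensions $c$ and $c'$.
\begin{enumerate}[label=(\alph*)]
\item If $c+c'\le m$, then $Y$ and $Y'$ intersect.
\item If $2c\le m$, then $\pi_1(Y)\to\Lambda$ is surjective. Equivalently, the preimage of $Y$ in $X$ is connected.
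\end{enumerate}
\end{theoremIntro}

Nothing is assumed about the singularities, the equations or the normal bundle of $Y$. When $Y$ is normal, the monodromy group of its resolutions is therefore all of $\Lambda$. The conclusion of (b) fails for some smooth $Y$ whenever $n/2<c<n$, see Section \ref{sec-lefschetz}. Since $m/n$ tends to $1$ with the rank, the range is asymptotically optimal.

Theorem \ref{thm-lefschetz} relies on the following constraint, and Theorem \ref{thm-thin} on a variant of it. It holds for arbitrary discrete groups.

\begin{propositionIntro}\label{prop-harmonic}
There is a non-zero positive $G$-invariant form $\Omega$ of bidegree $(n-m,n-m)$ on $X$ with the following property. If $\Gamma<G$ is discrete, torsion-free and of infinite covolume, then $\Omega\wedge\alpha=0$ for every $L^2$ harmonic form $\alpha$ on $X/\Gamma$.
\end{propositionIntro}

For the non-uniform lattice $\Sp_{2g}(\Z)$, the cusps allow a bound on the dimension which is linear in $g$. No assumption on the degenerations is needed.

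\begin{theoremIntro}\label{thm-Ag}
Consider a principally polarized Abelian scheme of relative dimension $g\ge2$ over a smooth connected complex quasi-projective variety $B$. Suppose that its monodromy group is Zariski dense in $\Sp_{2g}$, and that the image of $B$ in $\mathcal{A}_g$ has dimension at least $2g-1$. Then the monodromy group has finite index in $\Sp_{2g}(\Z)$.
\end{theoremIntro}

We do not know the optimal bounds in Theorems \ref{thm-thin} and \ref{thm-Ag}. Nor do we know whether Theorem \ref{thm-thin} has an analogue for discrete groups that lie in no lattice.

Let us compare these statements with earlier work. Cycles of small codimension in locally symmetric spaces have been studied through critical exponents and spectral gaps by Fr\k{a}czyk and Lowe \cite{FL} and by Connell, McReynolds and Wang \cite{CMW}. These methods apply to totally geodesic cycles as well, so for the classical domains they are confined to codimensions linear in the rank. Our bounds are a fixed proportion of the dimension. The usual arithmeticity criteria for monodromy groups, such as \cite{SV}, rest on unipotent elements, and the lattices of Corollary \ref{cor-monodromy} have none. The hyperelliptic locus has dimension exactly $2g-1$, and the arithmeticity of its monodromy is a theorem of A'Campo \cite{ACampo}.

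Theorem \ref{thm-lefschetz} is the analogue of results of Fulton and Hansen for projective spaces \cite{FH,FLaz} and of Debarre for Abelian varieties \cite{Debarre}. Their proofs use that subvarieties can be moved by automorphisms, which is impossible here. The idea of lifting a neighborhood of $Y$ to the covering defined by $\pi_1(Y)$ is due to Nori \cite{Nori83}. Napier and Ramachandran \cite{NR} combined it with $L^2$ methods, assuming that the normal bundle is ample. The Vogan--Zuckerman classification has been used to compute products and restrictions of cohomology classes of Shimura varieties in \cite{CV,Venky01,Bergeron}, and Section \ref{sec-harmonic} follows this line. The use of the Ax--Schanuel theorem to produce intersections of the expected dimension comes from \cite{ES,KU}. Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST} applied it to the Hecke translates of $\mathcal{A}_1\times\mathcal{A}_{g-1}$, and proved that generic compact subvarieties of $\mathcal{A}_g$ have dimension at most $g-1$. We borrow from them the idea of intersecting with products.

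Section \ref{sec-generic} contains the transversality properties of generic subvarieties, and Section \ref{sec-harmonic} the results on harmonic forms. Theorem \ref{thm-lefschetz} is proved in Section \ref{sec-lefschetz} and Theorem \ref{thm-thin} in Section \ref{sec-thin}. Section \ref{sec-Ag}, which depends only on Section \ref{sec-generic}, proves Theorem \ref{thm-Ag}.

\tableofcontents

\section{Generic subvarieties and invariant forms}\label{sec-generic}

\subsection{Invariant forms attached to subspaces}

Throughout, $G$ is a connected linear simple Lie group, $K$ is the stabilizer of a point $o\in X$, and $\omega$ is an invariant K\"ahler form. We write $\mathfrak{g}_\C=\p^-\oplus\kk_\C\oplus\p^+$ and $\p_\C=\p^+\oplus\p^-$, and we identify $T_oX$ with $\p^+$. The Harish-Chandra embedding realizes $X$ as a bounded convex domain of $\p^+$, which is itself Zariski open in the compact dual $\check X$. The subgroup $\exp(\p^+)$ of $G_\C$ acts on $\p^+$ by translations, and the stabilizer of $o$ in $G_\C$ acts on $T_oX$ through $K_\C$.

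For a complex subspace $E\subset\p^+$, we put $X_E=X\cap E$. Every complete totally geodesic complex submanifold through $o$ is of this form. Two subspaces are \textit{transverse} if their sum is the whole space.

A form is called \textit{positive} if at each point it is a non-negative combination of products of forms $i\ell\wedge\bar\ell$, with $\ell$ of type $(1,0)$. Let $\nu_E$ be the pull-back of the volume form of $E^\perp$ by the orthogonal projection. It is positive, and its restriction to a complex subspace is non-zero if and only if this subspace is transverse to $E$. The average
\[
\Omega_E=\int_K\nu_{kE}\,dk
\]
extends to a positive $G$-invariant form on $X$. Like all invariant forms, it is parallel and closed. For a form $\beta$ of degree $2\dim E$, let $\beta(E)$ be its value on an oriented orthonormal basis of $E$. Then $\nu_E\wedge\beta=\beta(E)\,d\!\vol$, and hence
\begin{equation}\label{eq-dual}
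\Omega_E\wedge\beta=\beta(E)\,d\!\vol\qquad\text{if $\beta$ is invariant.}
\end{equation}
Since the Hodge star preserves invariant forms, an invariant form is determined by its products with the invariant forms of complementary degree.

\subsection{Transversality}

In this subsection $\Lambda$ is a torsion-free arithmetic lattice, not necessarily cocompact, and $\pi:X\to S=X/\Lambda$ is the projection. In rank at least two all lattices are arithmetic \cite{Margulis}. We use the following consequence of the Ax--Schanuel theorem of Mok, Pila and Tsimerman.

\begin{theorem*}[{\cite[Theorem 1.1]{MPT}}]
Let $Y\subset S$ be an irreducible algebraic subvariety of codimension $c$, and let $A\subset\check X$ be an irreducible algebraic subvariety. If an irreducible component of $A\cap\pi^{-1}(Y)$ has dimension greater than $\dim A-c$, then its image in $S$ lies in a proper weakly special subvariety.
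\end{theorem*}

The adjoint group defining $S$ is $\Q$-simple. Hence every proper weakly special subvariety of positive dimension lies in a proper special subvariety. We call a point of $X$ \textit{very general} if its image lies in no proper special subvariety. A \textit{sheet} of $Y$ is a non-empty locally closed complex submanifold $T\subset\pi^{-1}(Y)$ with $\dim T=\dim Y$. If $Y$ is generic, every sheet contains very general points, by Baire's theorem.

\begin{lemma}\label{lem-meet}
Let $Y\subset S$ be generic of codimension $c$, and let $T$ be a sheet of $Y$. Let $h_0\in G$ be such that $h_0o$ is a very general point of $T$, and let $E\subset\p^+$ be a subspace with $\dim E\ge c$. Then $hX_E$ meets $T$ for all $h$ in a neighborhood of $h_0$ in $G$, and the intersection is transverse for almost all such $h$.
\end{lemma}

\begin{proof}
Put $y=h_0o$ and $r=n-\dim E$, and let $\ell:\p^+\to\C^r$ be a linear map with kernel $E$. Suppose that $T\cap h_0X_E$ has dimension greater than $\dim E-c\ge0$ at $y$. The theorem above then places $\pi(y)$ on a proper weakly special subvariety of positive dimension, which is excluded.

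So the zero set of $\ell\circ h_0^{-1}:T\to\C^r$ has codimension $r$ at $y$. On a suitable $r$-dimensional submanifold of $T$ through $y$, this map has an isolated zero at $y$. Such a zero has positive local degree, and therefore $\ell\circ h^{-1}$ has a zero on $T$ for $h$ close to $h_0$. The last assertion is the parametric transversality theorem, applied to the submersion $G\times X_E\to X$.
\end{proof}

\begin{corollary}\label{cor-nondeg}
Let $Y\subset S$ be generic of codimension $c$, and let $E\subset\p^+$ be a subspace with $\dim E\ge c$. There is $h\in G$ such that $ho$ is a smooth point of $\pi^{-1}(Y)$, at which the tangent space is transverse to $h_*E$. In particular $\Omega_E$ does not vanish identically on $Y$.
\end{corollary}

\begin{proof}
Take a sheet $T$ in the smooth locus. By Lemma \ref{lem-meet}, some $h_1X_E$ meets $T$ transversally at a point $x=h_1z$, with $z\in X_E$. Choose $h_2\in G$ with $h_2o=x$. The element $h_2^{-1}h_1\exp(z)$ of $G_\C$ fixes $o$, and its differential sends $E$ to $h_{2*}^{-1}T_x(h_1X_E)$. Hence $h_{2*}^{-1}T_xT$ is transverse to $kE$ for some $k\in K_\C$. This condition on $k$ is Zariski open and $K$ is Zariski dense in $K_\C$, so we may take $k\in K$. Put $h=h_2k$.
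\end{proof}

\begin{lemma}\label{lem-dense}
Let $f:B\to S$ be an algebraic map from a smooth connected variety. If $\Gamma=f_*\pi_1(B)$ is Zariski dense in $G$, then the closure of $f(B)$ is generic.
\end{lemma}

\begin{proof}
Otherwise the lift of $f$ to the universal covering of $B$ takes values in a proper complete totally geodesic submanifold of $X$. The smallest such submanifold is $\Gamma$-invariant. The Lie algebra of its stabilizer is then a non-zero proper subalgebra of $\mathfrak{g}$ normalized by $\Gamma$, hence an ideal. This contradicts the simplicity of $\mathfrak g$.
\end{proof}

\subsection{Thom forms}

Let $Y$ be an irreducible compact subvariety of dimension $d$ of a K\"ahler manifold $M$. Choose compactly supported real vector fields $V_1,\dots,V_l$ which span $TM$ along $Y$. For $t\in\R^l$, let $\Phi_t$ be the time-one flow of $\sum t_jV_j$. Let $\chi_\epsilon$ be a smooth probability density supported in $\{|t|<\epsilon\}$, and consider the closed current
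\[
\eta_\epsilon=\int\chi_\epsilon(t)\,\Phi_{t*}[Y]\,dt .
\]
For small $\epsilon$, the maps $t\mapsto\Phi_t(y)$ with $y\in Y$ are submersions on $\{|t|<\epsilon\}$, so $\eta_\epsilon$ is a smooth form. We call it a \textit{Thom form} of $Y$. Its support is compact and shrinks to $Y$, and $\int_M\eta_\epsilon\wedge\beta=\int_Y\beta$ for every closed smooth form $\beta$.

\begin{lemma}\label{lem-thom}
Let $\Psi$ be a bounded Borel $(d,d)$-form on $M$, and let $\Psi_0$ be a continuous $(d,d)$-form such that $\Psi-\Psi_0$ is positive, both forms being real. Then
\[
\liminf_{\epsilon\to0}\int_M\eta_\epsilon\wedge\Psi\ge\int_Y\Psi_0 .
\]
\end{lemma}

\begin{proof}
The identity $\int_M\eta_\epsilon\wedge\Psi=\int\chi_\epsilon(t)\int_Y\Phi_t^*\Psi\,dt$ is an equality between measures, so it holds for bounded Borel forms. The oriented tangent planes of $\Phi_t(Y)$ are uniformly within distance $O(|t|)$ of complex planes. Therefore $\Phi_t^*(\Psi-\Psi_0)\ge-C|t|\,d\!\vol_Y$ on the smooth locus of $Y$, for some constant $C$. Finally $Y$ has finite volume, and $\int_Y\Phi_t^*\Psi_0$ tends to $\int_Y\Psi_0$ as $t\to0$.
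\end{proof}

\section{Square-integrable harmonic forms}\label{sec-harmonic}

In this section $\Gamma$ is any discrete and torsion-free subgroup of $G$, and $M=X/\Gamma$. We will use repeatedly that \textit{a closed compactly supported form $\eta$ is cohomologous to an $L^2$ harmonic form $\alpha$}. Indeed, by Kodaira's decomposition there is such an $\alpha$ for which $\eta-\alpha$ is an $L^2$ limit of differentials of compactly supported forms. Then $\eta-\alpha$ pairs to zero with all closed compactly supported forms, and it is exact by Poincar\'e duality.

\subsection{The values of a harmonic form}

An element $\xi\in i\kk$ acts on $\p_\C^*$ with real eigenvalues, which we call weights. Complex conjugation changes the sign of the weights. Let $\varepsilon_\xi$ be a generator of the top exterior power of the sum of the eigenspaces of positive weight. Let $\mathcal{I}$ be the ideal of $\bigwedge\p_\C^*$ generated by all the $\varepsilon_\xi$ with $\xi\ne0$. It is $K$-invariant, so it defines a subbundle of the bundle of complex forms on $M$.

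We need the following part of the classification of Vogan and Zuckerman, combined with \cite[Proposition II.3.1]{BW}.

\begin{theorem*}[\cite{VZ}]
Consider an irreducible unitary representation of $G$ on which the Casimir operator vanishes, and a $K$-type which occurs both in this representation and in $\bigwedge\p_\C$. Then there are a Cartan subalgebra $\mathfrak{t}\subset\kk$ and $\xi\in i\mathfrak{t}$ such that the sum of the non-compact roots which are positive on $\xi$ is an extremal weight of this $K$-type.
\end{theorem*}

\begin{lemma}\label{lem-values}
Every $L^2$ harmonic form $\alpha$ on $M$ can be written $\alpha_0+\alpha_1$, where $\alpha_0$ is an invariant form and $\alpha_1$ is a section of $\mathcal{I}$ which is pointwise orthogonal to the invariant forms. If $M$ has infinite volume, then $\alpha_0=0$.
\end{lemma}

\begin{proof}
View $\alpha$ as a $K$-equivariant linear map $\bigwedge\p_\C\to L^2(\Gamma\backslash G)$. By Kuga's formula, its image is killed by the Casimir operator. Decompose $L^2(\Gamma\backslash G)$ as a direct integral of irreducible representations. We see that every $K$-type on which $\alpha$ is non-zero is as in the theorem above.

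Let $\alpha_0$ be the component of the trivial $K$-type. Its coefficients in a basis of invariant forms are $L^2$ harmonic functions on the complete manifold $M$. They are therefore constant, and zero if the volume is infinite.

For any other $K$-type we have $\xi\ne0$. The corresponding component of $\alpha$ takes values in the dual isotypic subspace of $\bigwedge\p_\C^*$. This subspace is spanned by the $K$-translates of its vectors of weight opposite to the given extremal weight. On these vectors, $-\xi$ acts by its largest eigenvalue on $\bigwedge\p_\C^*$, namely the sum of all its positive weights. They are thus multiples of $\varepsilon_{-\xi}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-harmonic}}

Let $v\in\p^-$ be a root vector for the lowest root, and define
\[
E_0=\{z\in\p^+\mid[z,v]=0\},\qquad\Omega=\Omega_{E_0}.
\]
The space $E_0$ is spanned by the root spaces of $\p^+$ whose roots are orthogonal to the highest root. The subdomain $X_{E_0}$ is a copy of a maximal boundary component of $X$, and $\dim E_0=m$. Proposition \ref{prop-harmonic} follows from Lemma \ref{lem-values} and the next lemma.

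\begin{lemma}\label{lem-omega}
We have $\Omega\wedge\mathcal{I}=0$.
\end{lemma}

\begin{proof}
Fix a non-zero $\xi\in i\kk$ and put $L=\{z\in\p^+\mid[\xi,z]=0\}$. We first show that $\Omega$ vanishes on $L$. Let $(\cdot,\cdot)$ be the Killing form. For $k\in K$, consider the linear form on $\p^+$ given by
\[
z\longmapsto([z,kv],\xi)=(z,[kv,\xi])=-(kv,[z,\xi]).
\]
It vanishes on $kE_0$ and on $L$, and it is non-zero as soon as $[kv,\xi]\ne0$. The orbit $Kv$ spans $\p^-$, on which $\kk_\C$ acts faithfully. Hence $[kv,\xi]\neq0$ outside a proper analytic subset of the connected group $K$. So for almost every $k$, the spaces $kE_0$ and $L$ are not transverse, and $\Omega|_L=0$.

Now expand $\Omega$ in a basis of eigenvectors of $\xi$ in $\p_\C^*$. As $\Omega$ is $K$-invariant, each monomial has total weight zero. The monomials whose factors all have weight zero add up to $\Omega|_L=0$. Every other monomial has a factor of positive weight, so its product with $\varepsilon_\xi$ vanishes.
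\end{proof}

\subsection{Restriction to small subdomains}

In case (S) we have $\p^+=\mathrm{Sym}^2\C^g$, and we put $E_1=\mathrm{Sym}^2\C^a$. In case (U) we have $\p^+=\C^p\otimes\C^q$, and we put $E_1=\C^a\otimes\C^b$. In both cases $X_1=X_{E_1}$ is a subdomain of dimension $\kappa$, associated with $\Sp_{2a}(\R)$ or $\SU(a,b)$.

\begin{proposition}\label{prop-restriction}
If $M$ has infinite volume, then every $L^2$ harmonic form on $M$ pulls back to zero on $hX_1$, for every $h\in G$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-values}, it suffices to show that $\varepsilon_\xi$ vanishes on $E_1$ for all $\xi\ne0$.

In case (S), there is a basis $(\ell_i)$ of $(\C^g)^*$ and there are real numbers $x_i$, not all zero, such that $\ell_i\ell_j$ has weight $x_i+x_j$. Let $t=\max|x_i|$. Replacing $\xi$ by $-\xi$ conjugates $\varepsilon_\xi$. So we may assume that $x_1=t$ and that at most $g/2$ of the $x_j$ are equal to $-t$. Then $\varepsilon_\xi$ is divisible by the product of at least $g/2$ of the forms $\ell_1\ell_j$. Their restrictions to $E_1$ lie in the space $\ell_1\cdot(\C^a)^*$, which has dimension at most $a<g/2$. Hence their product vanishes on $E_1$.

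In case (U), there are bases $(\ell_i)$ and $(\ell'_j)$ of $(\C^p)^*$ and $(\C^q)^*$ such that $\ell_i\otimes\ell'_j$ has weight $x_i-y_j$. Here $y_1\le\dots\le y_q$, and these weights are not all zero. Suppose that $\varepsilon_\xi$ does not vanish on $E_1$. For fixed $i$, the restrictions of the forms $\ell_i\otimes\ell'_j$ span a space of dimension at most $b$, and so do their conjugates. Hence at most $b$ of the $y_j$ are smaller than $x_i$, and at most $b$ are larger. This means that $y_{q-b}\le x_i\le y_{b+1}$. As $q-b\ge b+1$, all the $x_i$ are equal. Choose $j$ with $y_j\neq x_1$. Then $\varepsilon_\xi$ is divisible by the product of the $p$ forms $\ell_i\otimes\ell'_j$, or by its conjugate. This product vanishes on $E_1$ because $p>a$, a contradiction.
\end{proof}

\section{The Lefschetz theorem}\label{sec-lefschetz}

\subsection{A B\'ezout formula}

Let $M=X/\Gamma$ be as in Section \ref{sec-harmonic}, and let $Y\subset M$ be an irreducible compact subvariety. The tangent space at a smooth point $y$ of $Y$ determines a subspace $E_y\subset\p^+$, up to the action of $K$. We define the positive invariant form
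\[
\Theta_Y=\int_Y\Omega_{E_y}\,d\!\vol(y).
\]

\begin{proposition}\label{prop-bezout}
Let $Y,Y'\subset M$ be irreducible compact subvarieties of codimensions $c$ and $c'$, with $j=m-c-c'\ge0$. Let $\eta$ be a Thom form of $Y$. Then
\begin{equation}\label{eq-bezout}
\int_{Y'}\eta\wedge\Omega\wedge\omega^{j}=\frac{1}{\vol(M)}\int_{Y'}\Theta_Y\wedge\Omega\wedge\omega^{j},
\end{equation}
where the right-hand side is zero if $\vol(M)=\infty$.
\end{proposition}

\begin{proof}
Let $\alpha=\alpha_0+\alpha_1$ be an $L^2$ harmonic form cohomologous to $\eta$, decomposed as in Lemma \ref{lem-values}. By Stokes' theorem and Lemma \ref{lem-omega}, we may replace $\eta$ by $\alpha_0$ in the left-hand side. This settles the case of infinite volume.

Suppose that the volume is finite. Invariant forms are then $L^2$ harmonic, and $\alpha$ is the orthogonal projection of $\eta$ onto the $L^2$ harmonic forms. For an invariant form $\beta$ of degree $2\dim Y$, Formula \eqref{eq-dual} gives
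\[
\int_M\alpha_0\wedge\beta=\int_M\eta\wedge\beta=\int_Y\beta(E_y)\,d\!\vol(y)=\frac{1}{\vol(M)}\int_M\Theta_Y\wedge\beta .
\]
Hence $\alpha_0=\Theta_Y/\vol(M)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-lefschetz}}

\begin{proof}[Proof of Theorem \ref{thm-lefschetz}]
Put $S=X/\Lambda$ and assume that $j=m-c-c'\ge0$. We first show that the number
\[
I(Y,Y')=\int_{Y'}\Theta_Y\wedge\Omega\wedge\omega^{j}
\]
is positive. It is the integral over $(y,y',k,k')\in Y\times Y'\times K\times K$ of the non-negative quantity $(\nu_{kE_y}\wedge\nu_{k'E_0}\wedge\omega^j)(E_{y'})$. Locally on the smooth loci, $E_y$ and $E_{y'}$ can be chosen continuously. So it suffices to find one point where this quantity is positive.

Since $m\ge c$, Corollary \ref{cor-nondeg} gives $y$ and a choice of $E_y$ transverse to $E_0$. The space $E=E_y\cap E_0$ has dimension $m-c\ge c'$, and $\nu_{E_y}\wedge\nu_{E_0}$ is a positive multiple of $\nu_E$. Applying Corollary \ref{cor-nondeg} again, we find $y'$ and a choice of $E_{y'}$ transverse to $E$. Then $(\nu_E\wedge\omega^j)(E_{y'})>0$, as required.

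If $Y$ and $Y'$ were disjoint, we could choose $\eta$ vanishing near $Y'$, and \eqref{eq-bezout} would give $I(Y,Y')=0$. This proves (a).

For (b), let $\Gamma$ be the image of $\pi_1(Y)$ in $\Lambda$, and let $M=X/\Gamma$. The pair $(S,Y)$ can be triangulated, so $Y$ is a deformation retract of an open neighborhood $U$. The covering $M\to S$ has a section over $U$, which identifies $U$ isometrically with an open subset of $M$. Construct a Thom form $\eta$ of $Y$ from vector fields supported in $U$. With $Y'=Y$, the left-hand side of \eqref{eq-bezout} is then the same in $M$ and in $S$, and so is $I(Y,Y)$. Thus
\[
\frac{I(Y,Y)}{\vol(M)}=\frac{I(Y,Y)}{\vol(S)}>0 .
\]
It follows that $\vol(M)=\vol(S)$, and so $\Gamma=\Lambda$.
\end{proof}

\begin{example}
Suppose that $n/2<c<n$. As $\Lambda$ is residually finite, there is a connected covering $S'\to S$ of finite degree at least two. Let $Y'\subset S'$ be the intersection of $c$ very general members of a very ample linear system. The pairs of distinct points of $S'$ with the same image in $S$ form a variety of dimension $n$, and containing such a pair imposes $2c>n$ conditions on $Y'$. Hence $Y'$ embeds in $S$. Its image is a smooth generic subvariety of codimension $c$, whose fundamental group maps into the proper subgroup $\pi_1(S')$ of $\Lambda$.
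\end{example}

\section{Compact subvarieties of infinite coverings}\label{sec-thin}

The proof of Theorem \ref{thm-thin} has two parts. We first show that a large compact subvariety $Y$ of $X/\Gamma$ forces many translates of $X_1$ to close up in $X/\Gamma$. We then show that on average these compact totally geodesic manifolds intersect $Y$ positively. If the volume is infinite, this contradicts Proposition \ref{prop-restriction}.

\subsection{Rational products}

In cases (S) and (U), the lattice $\Lambda$ is commensurable with the group of integral points of the special unitary group $\mathbf{G}$ of a Hermitian space $V$. The group $\mathbf{G}$ is defined over a totally real field $F$. It gives $G$ at one real place and is compact at the others. In case (U) this is the hypothesis. In case (S) it follows from the arithmeticity theorem \cite{Margulis} and the classification of groups of type $C_g$, the space $V$ having rank $g$ over a quaternion division algebra.

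The subgroup $\mathcal{C}=\mathbf{G}(F)$ is dense in $G$ and commensurates $\Lambda$. Theorem \ref{thm-thin} is not affected by passing to finite coverings, so we assume that $\Lambda\subset\mathcal{C}$.

By diagonalizing the Hermitian form, we find an orthogonal decomposition $V=V_1\oplus V_2$, where $V_1$ has rank $a$ in case (S) and signature $(a,b)$ in case (U). Let $H_1$ and $H_2$ be the corresponding commuting subgroups of $G$:
\[
H_1\times H_2=\Sp_{2a}(\R)\times\Sp_{2g-2a}(\R)\quad\text{or}\quad\SU(a,b)\times\SU(p-a,q-b).
\]
We choose $o$ compatible with the decomposition. Then $H_1o$ is the subdomain $X_1$ of Proposition \ref{prop-restriction}, and $X_2=H_2o$ is a subdomain of dimension at least $\kappa$. The orbit $H_1H_2o$ is a subdomain isomorphic to $X_1\times X_2$. The group $H_1$ has real rank at least two, and $\mathcal{C}\cap H_1$ is dense in $H_1$. For all $s\in\mathcal{C}$, the group $\Lambda\cap sH_is^{-1}$ is a cocompact lattice of $sH_is^{-1}$.

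From now on $\Gamma<\Lambda$ and $Y\subset M=X/\Gamma$ are as in Theorem \ref{thm-thin}. Let $c<\kappa$ be the codimension of $Y$, let $\widetilde{Y}$ be its preimage in $X$, and let $T$ be the smooth locus of $\widetilde{Y}$. It is a sheet of the image of $Y$ in $X/\Lambda$. By Lemma \ref{lem-meet}, there is a non-empty open set $O\subset G$ such that both $hX_1$ and $hX_2$ meet $T$ for all $h\in O$.

\begin{lemma}\label{lem-cocompact}
Let $D\subset X$ be a closed subset on which a subgroup $\Lambda_D$ of $\Lambda$ acts cocompactly. Then $\Gamma\cap\Lambda_D$ acts cocompactly on $\widetilde{Y}\cap D$.
\end{lemma}

\begin{proof}
Write $\widetilde{Y}=\Gamma C$ and $D=\Lambda_DC'$ with $C$ and $C'$ compact. The set $\Sigma$ of all $\lambda\in\Lambda$ such that $\lambda C'$ meets $C$ is finite. If $\lambda\in\Lambda_D$ and $\lambda C'$ meets $\widetilde{Y}$, then $\lambda$ belongs to $\Gamma\Sigma\cap\Lambda_D$. This set is a finite union of cosets $(\Gamma\cap\Lambda_D)\lambda_i$.
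\end{proof}

\begin{proposition}\label{prop-closed}
For every $s\in O\cap\mathcal{C}$, the group $\Gamma\cap sH_1s^{-1}$ is a cocompact lattice of $sH_1s^{-1}$.
\end{proposition}

\begin{proof}
Replacing $o$, $H_i$ and $O$ by $so$, $sH_is^{-1}$ and $Os^{-1}$, we may assume that $s=1$. Put $\Lambda_i=\Lambda\cap H_i$ and $\Delta=\Gamma\cap(\Lambda_1\times\Lambda_2)$. Let $\Delta_1$ be the projection of $\Delta$ to $\Lambda_1$.

By Lemma \ref{lem-cocompact}, the analytic space $W=(\widetilde{Y}\cap(X_1\times X_2))/\Delta$ is compact. So its image in $X_1/\Delta_1$ is a compact analytic subset. For $h\in H_1$ close to the identity, $hX_2=\{ho\}\times X_2$ meets $\widetilde{Y}$. This image therefore has non-empty interior, and it is all of $X_1/\Delta_1$. Hence $\Delta_1$ is a cocompact lattice of $H_1$.

The analytic subset $\widetilde{Y}\cap X_1$ is non-empty, of dimension at least $\kappa-c>0$. It lies in a bounded domain, so it is not compact. By Lemma \ref{lem-cocompact}, the group $\Gamma\cap H_1$ acts cocompactly on it, and is thus infinite. But $\Gamma\cap H_1$ is a normal subgroup of $\Delta_1$. By the normal subgroup theorem of Margulis \cite{Margulis}, an infinite normal subgroup of a lattice in a simple Lie group of rank at least two with finite center has finite index.
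\end{proof}

\subsection{Proof of Theorem \ref{thm-thin}}

For $s\in\mathcal{C}$ and a continuous function $\varphi$ on $\Lambda\backslash G$, let $\mathsf{T}_s\varphi(\Lambda h)$ be the mean of the values $\varphi(\Lambda s'h)$, where $s'$ runs over the finite set $\Lambda\backslash\Lambda s\Lambda$. We use the equidistribution of Hecke points.

\begin{theorem*}[\cite{COU,EO}]
There is a sequence $(s_j)$ in $\mathcal{C}$ such that, for every continuous function $\varphi$ on $\Lambda\backslash G$, the functions $\mathsf{T}_{s_j}\varphi$ converge pointwise to the mean value of $\varphi$.
\end{theorem*}

\begin{proof}[Proof of Theorem \ref{thm-thin}]
Suppose that $\Gamma$ has infinite index, so that $M$ has infinite volume. Let $\mathcal{U}$ be the image of $OH_1$ in $\Gamma\backslash G$. It is open and $H_1$-invariant.

\underline{Step 1.} If $s\in\mathcal{C}$ and the orbit $\Gamma sH_1$ meets $\mathcal{U}$, then this orbit is compact.

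Indeed, $\gamma sh\in O$ for some $\gamma\in\Gamma$ and $h\in H_1$. By density we may take $h\in\mathcal{C}\cap H_1$, and Proposition \ref{prop-closed} applies to $\gamma sh$.

\underline{Step 2.} We construct a limit of measures carried by compact orbits.

Let $\mu$ be the $H_1$-invariant probability measure on $\Lambda\backslash\Lambda H_1$, and define $\mu_j(\varphi)=\mu(\mathsf{T}_{s_j}\varphi)$. The measure $\mu_j$ is $H_1$-invariant, and it is carried by finitely many orbits $\Lambda sH_1$ with $s\in\mathcal{C}$. By dominated convergence, $\mu_j$ tends to the Haar probability measure. Let $\widetilde{\mu}_j$ be the lift of $\mu_j$ to the covering space $\Gamma\backslash G$. These lifts converge vaguely to a Haar measure $dh$.

Let $\sigma_j$ be the restriction of $\widetilde{\mu}_j$ to $\mathcal{U}$. By Step 1, it is a countable sum of invariant measures on compact $H_1$-orbits. After passing to a subsequence, $\sigma_j$ converges vaguely on $\Gamma\backslash G$. The limit is at most $dh$, and it agrees with $dh$ on the open set $\mathcal{U}$. It is therefore of the form $f\,dh$, for a Borel function $f$ with $\mathbf{1}_{\mathcal{U}}\le f\le1$.

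\underline{Step 3.} The limit pairs to zero with every Thom form $\eta$ of $Y$.

Put $\beta=\nu_{E_1}\wedge\omega^{\kappa-c}$. It is a positive form of bidegree $(d,d)$ on $T_oX$, where $d=\dim Y$. Define a compactly supported continuous function $\varphi_\eta$ on $\Gamma\backslash G$ by
\[
(h^*\eta)_o\wedge\beta=\varphi_\eta(h)\,d\!\vol .
\]
Thus $\varphi_\eta(h)$ is the value of $\eta\wedge\omega^{\kappa-c}$ on the tangent space of $hX_1$ at $ho$. The integral of $\varphi_\eta$ over a compact orbit $\Gamma sH_1$ is a multiple of
\[
\int_Z\eta\wedge\omega^{\kappa-c},\qquad\text{where }Z=sX_1/(\Gamma\cap sH_1s^{-1}).
\]
Since $Z$ is compact, we may replace $\eta$ by a cohomologous $L^2$ harmonic form. The integral then vanishes by Proposition \ref{prop-restriction}. Hence $\sigma_j(\varphi_\eta)=0$ for all $j$, and $\int\varphi_\eta f\,dh=0$. Integrating first along the fibers of $\Gamma\backslash G\to M$, we obtain
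\begin{equation}\label{eq-zero}
\int_M\eta\wedge\Psi_f=0,\qquad\text{where }(\Psi_f)_{ho}=\int_Kf(hk)\,(hk)_*\beta\,dk .
\end{equation}
The form $\Psi_f$ is a bounded positive Borel form of bidegree $(d,d)$, and it does not depend on $\eta$.

\underline{Step 4.} We reach a contradiction.

By Lemma \ref{lem-meet}, there is $h_1\in OH_1$ such that $h_1o\in T$ and $h_1X_1$ is transverse to $T$ at this point. Then $h_{1*}\beta$ is strictly positive on the tangent space of $T$ at $h_1o$. Choose a continuous function $f_0$ on $\Gamma\backslash G$ with $0\le f_0\le\mathbf{1}_{\mathcal{U}}$ and $f_0(h_1)>0$. The form $\Psi_{f_0}$ is continuous and positive, and $\int_Y\Psi_{f_0}>0$. Moreover $\Psi_f-\Psi_{f_0}$ is positive. Lemma \ref{lem-thom} gives $\int_M\eta_\epsilon\wedge\Psi_f>0$ for small $\epsilon$, which contradicts \eqref{eq-zero}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-monodromy}]
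Put $\Gamma=f_*\pi_1(B)$. The map $f$ lifts to $X/\Gamma$, and the image of the lift is an irreducible compact subvariety of the same dimension as $f(B)$. By Lemma \ref{lem-dense}, Theorem \ref{thm-thin} applies to it.
\end{proof}

\section{Families of Abelian varieties}\label{sec-Ag}

In this section $V=\Q^{2g}$ carries its standard symplectic form $\langle\cdot,\cdot\rangle$. The domain $X$ is the set of complex structures $J$ on $V_\R$ for which $\langle\cdot,J\cdot\rangle$ is a scalar product. The $i$-eigenspaces form the Hodge bundle $\mathcal{F}$, and they embed $X$ in the Lagrangian Grassmannian $\check X$.

Let $B$ be as in Theorem \ref{thm-Ag}. After replacing $B$ by a finite covering, the monodromy group $\Gamma$ lies in the principal congruence subgroup $\Lambda$ of level $3$. We then have an algebraic map $f:B\to S=X/\Lambda$, and all local monodromies are unipotent. The closure of $f(B)$ is generic by Lemma \ref{lem-dense}. The main point is that the family must have a degeneration of the simplest kind.

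\subsection{Existence of a degeneration of rank one}

\begin{proposition}\label{prop-transvection}
The group $\Gamma$ contains a transvection $x\mapsto x+t\langle x,v\rangle v$, where $v\in V$ and $t\in\Q$ are non-zero.
\end{proposition}

\begin{proof}
Restricting the family replaces $\Gamma$ by a subgroup. By passing to a smooth locally closed subvariety through a very general point, we may thus assume that $\dim B=2g-1$, that $f$ is generically finite and that the closure of its image is generic. Let $\overline{B}$ be a smooth projective compactification of $B$ with simple normal crossings boundary. Let $\overline{\mathcal{F}}$ be the canonical extension of the Hodge bundle to $\overline{B}$, and put $\lambda_i=c_i(\overline{\mathcal{F}})$.

\underline{Step 1.} We have $\lambda_g\lambda_{g-1}\ne0$ in $H^*(\overline{B},\Q)$.

On $\check X$, the class $c_g(\mathcal{F}^*)$ is dual to the set of Lagrangians containing a given line. Iterating, $c_g(\mathcal{F}^*)c_{g-1}(\mathcal{F}^*)$ is dual to the set $A$ of Lagrangians containing a given isotropic plane. We can take for $A$ the compact dual of $X_E$, with $E=\mathrm{Sym}^2\C^{g-2}$. For a form $\beta$ invariant under the compact real form of $G_\C$, we have $\int_A\beta=\vol(A)\beta(E)$. By \eqref{eq-dual}, the invariant representative of the class of $A$ is a positive multiple of $\Omega_E$ at $o$.

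Curvature at $o$ changes sign when we pass from $\check X$ to $X$. So for the Hodge metric, the Chern form $c_g(\mathcal{F})\wedge c_{g-1}(\mathcal{F})$ on $X$ is a positive multiple of $\Omega_E$. Its integral over $B$ is positive by Corollary \ref{cor-nondeg}. Finally, the Chern forms of the Hodge metric compute the Chern numbers of the canonical extension \cite{Mumford,Kollar}.

\underline{Step 2.} Let $D$ be a boundary component, and let $r$ be the rank of the logarithm $N$ of the monodromy around $D$. Then $\lambda_i$ vanishes in $H^*(D,\Q)$ for $i>g-r$.

For $i=g$ this is proved in \cite{CMOP}. Near a point of $D$, let $e^{2\pi iz_j}$ be local equations of the boundary components, with monodromy logarithms $N_j$. The canonical extension of the flat bundle is trivialized by the sections $\exp(\sum z_jN_j)u$, with $u\in V_\C$. The $N_j$ commute, and in weight one their non-negative integral combinations have square zero \cite{Schmid}. Hence $N_jN=0$ for all $j$. It follows that the image $I$ of $N$ defines a flat subbundle of the canonical extension near $D$, and that $N$ defines a bundle map $\overline{\mathcal{F}}\to I$.

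This map is surjective along $D$. Indeed, by the nilpotent orbit theorem \cite{Schmid}, the fiber of $\overline{\mathcal{F}}$ at a point of $D$ is of the form $\exp(-\sum z_jN_j)\mathcal{F}_J$, for some $z_j\in\C$ and $J\in X$. Its image under $N$ is $N\mathcal{F}_J$. The subspace $I$ is isotropic and defined over $\R$, so $I\cap\mathcal{F}_J=0$. Taking symplectic orthogonals gives $\ker N+\mathcal{F}_J=V_\C$, whence $N\mathcal{F}_J=I$. Thus $\overline{\mathcal{F}}|_D$ has a flat quotient of rank $r$, which proves the claim.

\underline{Step 3.} Let $D_1,\dots,D_l$ be the boundary components with $r>0$. The map $f$ extends to the complement of their union. The top Chern class of the Hodge bundle vanishes in the rational Chow ring of $S$ \cite{vdG}. So $\lambda_g$ is a sum of classes pushed forward from the $D_i$. By Step 1 and the projection formula, $\lambda_{g-1}$ is non-zero on some $D_i$. By Step 2, the monodromy logarithm around this component has rank one, and its exponential is a transvection.
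\end{proof}

\subsection{Proof of Theorem \ref{thm-Ag}}

As in \cite{SV}, we use transvections to build a lattice in a unipotent radical, and then apply the following theorem. For subgroups of arithmetic groups it goes back to Raghunathan and Venkataramana.

\begin{theorem*}[\cite{BM}]
Let $G$ be a simple real algebraic group of real rank at least two. A discrete Zariski dense subgroup of $G$ which contains a lattice of the unipotent radical of a proper parabolic subgroup is a lattice of $G$.
\end{theorem*}

\begin{proof}[Proof of Theorem \ref{thm-Ag}]
Take $v$ and $t$ from Proposition \ref{prop-transvection}, and write $\tau_u(x)=x+t\langle x,u\rangle u$. Then $\tau_u\in\Gamma$ for all $u\in\Gamma v$.

For $w\in V_\R$ with $\langle v,w\rangle>0$, the set $X_w=\{J\in X\mid Jv=w\}$ is a subdomain of codimension $g$. Let $\widetilde{f}:\widetilde{B}\to X$ be the lift of $f$. Choose a sheet $T$ contained in its image, and a very general point $J_0\in T$. If $w$ is close to $J_0v$, then $X_w=hX_{J_0v}$ for some $h\in G$ close to the identity. By Lemma \ref{lem-meet}, there is an open neighborhood $O$ of $J_0v$ in $V_\R$ such that $X_w$ meets $T$ for all $w\in O$.

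We claim that for $w\in O\cap V$, we have $v+jw\in\Gamma v$ for all sufficiently divisible integers $j$. Let $P$ be the plane spanned by $v$ and $w$. Let $X_P$ and $X_{P^\perp}$ be the Siegel spaces of $P$ and $P^\perp$. Put
\[
\Lambda_1=\Lambda\cap\Sp(P),\qquad\Lambda_2=\Lambda\cap\Sp(P^\perp),\qquad\Delta=\Gamma\cap(\Lambda_1\times\Lambda_2),
\]
and let $\Delta_1$ be the projection of $\Delta$ to $\Lambda_1$. Let $W$ be the quotient of $\widetilde{f}^{-1}(X_P\times X_{P^\perp})$ by the preimage of $\Delta$ in $\pi_1(B)$. It is a union of connected components of the algebraic variety
\[
B\times_S\big(X_P/\Lambda_1\times X_{P^\perp}/\Lambda_2\big).
\]
For real $s$ close to $1$, the subdomains $X_{sw}$ are distinct fibers of $X_P\times X_{P^\perp}\to X_P$, and they all meet $T$. So some irreducible component of $W$ dominates the curve $X_P/\Lambda_1$. The fundamental group of its smooth locus then has image of finite index in $\Lambda_1$. Since the map lifts to $X_P/\Delta_1$, the group $\Delta_1$ has finite index in $\Lambda_1$. For $j$ sufficiently divisible, it thus contains the transvection of $P$ which fixes $w$ and sends $v$ to $v+jw$. This proves the claim.

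Now fix $w\in O\cap V$. Choose a basis $(u_i)$ of $P^\perp$, so small that $w\pm u_i\in O$ for all $i$. By the claim there is $j\ge1$ such that $z=v+jw$ and all the $z\pm ju_i$ lie in $\Gamma v$. Hence $\Gamma$ contains $\tau_z$ and the elements
\[
\tau_{z+ju_i}\,\tau_{z-ju_i}^{-1}:x\longmapsto x+2tj\big(\langle x,u_i\rangle z+\langle x,z\rangle u_i\big).
\]
They belong to the unipotent radical $U$ of the stabilizer of the line $\R z$. This is a Heisenberg group, whose quotient by its center is $z^\perp/\R z\simeq P_\R^\perp$. The element $\tau_z$ is a non-trivial element of the center, and the others project to a basis of this quotient. So the discrete group $\Gamma\cap U$ is a lattice of $U$. By the theorem above $\Gamma$ is a lattice of $\Sp_{2g}(\R)$, and it therefore has finite index in $\Sp_{2g}(\Z)$.
\end{proof}

\end{document}
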